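\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sK}{{}^*\!K}
\newcommand{\sQ}{{}^*\Q}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Counting elliptic curves over number fields]{Counting elliptic curves
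over\\ number fields by conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field, and for an elliptic curve $E/K$ write $N(E)$ for
the norm of its conductor. We prove that the number of $E/K$ with
$N(E)\le X$ is asymptotic to $c_KX^{5/6}$, where $c_K>0$ is a product of
local densities. For $K=\Q$ this is the formula predicted by Watkins.

We also prove, for every $K$, that the orderings by conductor and by height
have the same sets of density zero, and that the average rank is bounded when
the curves are ordered by conductor. The proofs rest on the recent uniform
Bombieri--Lang theorem of Alp\"oge et al., which we apply to slices of high
powers of a variety of binary quartic forms.
\end{abstract}

\maketitle

\section{Introduction}

The conductor is the invariant by which elliptic curves are tabulated, and
by which their $L$-functions are naturally ordered. Yet most statistical
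theorems about elliptic curves concern the ordering by height, because a
curve of small conductor may have an enormous equation. Extending a heuristic
of Brumer and McGuinness \cite{BM} for the discriminant, Watkins
\cite{Watkins} predicted that the number of elliptic curves over $\Q$ of
conductor at most $X$ is asymptotic to $cX^{5/6}$. For many years the best
upper bound was $O(X^{1+\varepsilon})$, due to Duke and Kowalski \cite{DK}.
Shankar, Shankar and Wang \cite{SSW} obtained asymptotics for certain large
families, in which the $j$-invariant is small and the ratio of discriminant
to conductor is restricted. Cowan \cite{Cowan} studied the distribution of
conductors among curves of bounded height. Very recently, Chan and Koymans
\cite{CK} have counted elliptic curves over $\Q$ by discriminant, and the
count over $\Q$ by conductor is the subject of the preprint \cite{Qcase}.
We know of no asymptotic formula for the count by conductor over any other
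number field. The purpose of this paper is to prove one over all of them.

\medskip

Let $K$ be a number field of degree $d$, with ring of integers $\OO$.
Elliptic curves over $K$ are always counted up to $K$-isomorphism. We write
$N(E)$ for the norm of the conductor of $E$. Given a model $y^2=x^3+Ax+B$ of
$E$, let $\fa(A,B)$ be the smallest fractional ideal $\fa$ with $A\in\fa^4$
and $B\in\fa^6$. The \textbf{height} of $E$ is
\[
H(E)=\Nm(\fa(A,B))^{-12}\prod_{\sigma:K\to\C}
\max\{4|\sigma A|^3,\;27|\sigma B|^2\}.
\]
It is independent of the model. The number of curves with $H(E)\le Y$ has
order of magnitude $Y^{5/6}$. Implied constants are allowed to depend on $K$.

\begin{thm}\label{thm:count}
Let $K$ be a number field. There is a constant $c_K>0$ such that
\[
\#\{E/K \; : \; N(E)\le X\}\;\sim\; c_KX^{5/6}\qquad\text{as $X\to\infty$}.
\]
\end{thm}

The constant $c_K$ is given in \eqref{eqn:cK}. In view of \cite{Qcase}, we
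claim no novelty for the statement of Theorem~\ref{thm:count} when $K=\Q$.

\begin{thm}\label{thm:rank}
Let $K$ be a number field.
\begin{enumerate}[(i)]
\item A set of elliptic curves over $K$ has density zero in the ordering by
$N(E)$ if and only if it has density zero in the ordering by $H(E)$.
\item The average of $\rank E(K)$ over the curves with $N(E)\le X$ remains
bounded as $X\to\infty$.
\end{enumerate}
\end{thm}

Our Diophantine input is the uniform Bombieri--Lang theorem of Alp\"oge et
al.\ \cite{UBL}, stated below as Theorem~\ref{thm:UBL}. All four theorems of
this introduction depend on it. The reader should be aware that its proof is
at present a formal one in Lean; see \cite[Remark 2.17]{BenPorath}. We do not
appeal to the $abc$ conjecture or to any other height inequality.

\medskip

Theorems~\ref{thm:count} and~\ref{thm:rank} are deduced from the following
two estimates, which say that the height is rarely much larger than the
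conductor.

\begin{thm}\label{thm:large}
Let $K$ be a number field, let $0<\eta\le 1$ and let $\varepsilon>0$. Then
\[
\#\{E/K \; : \; N(E)\le X,\ H(E)>X^{1+\eta}\}
\;\ll_{\eta,\varepsilon}\; X^{5/6-\eta/60+\varepsilon}.
\]
\end{thm}

\begin{thm}\label{thm:tail}
Let $K$ be a number field. There is some $\gamma>0$ such that, for all
$X,M\ge 1$,
\[
\#\{E/K \; : \; N(E)\le X,\ H(E)>MX\}\;\ll\;M^{-1/15}X^{5/6}+X^{5/6-\gamma}.
\]
\end{thm}

\medskip

Here is an outline of the argument. In Section~\ref{sec:ultra} we restate the
uniform Bombieri--Lang theorem as a property of an ultrapower of $K$. In
Section~\ref{sec:principle} we use it to bound sets of rational points on
which certain functions take small integral values, with no restriction on
the heights of the points themselves. The idea of slicing a variety by
integral linear forms until the slices are of general type, and then applying
uniform Bombieri--Lang to the slices, appears in work of Ben-Porath
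\cite{BenPorath} on Galois groups of polynomials. We slice a high power of
the variety, which makes the cost of the boundary negligible.

In Section~\ref{sec:klein} we attach to $E$ a rational point on a plane
quartic $G(x,y)=t$, where $G$ is a twist of Klein's tetrahedral form. Both
$G$ and $t$ are bounded in terms of $N(E)$ alone. This is a descent in the
manner of Darmon and Granville \cite{DG}; the link between Klein forms and
elliptic curves was exploited by Bennett and Dahmen \cite{BD}. In
Section~\ref{sec:forms} we construct the pluricanonical forms required by the
counting principle, and in Section~\ref{sec:large} we deduce
Theorem~\ref{thm:large}. Curves of height at most $X^{1+\eta}$ are accessible
to an elementary sieve when $\eta$ is small, and this gives
Theorem~\ref{thm:tail} in Section~\ref{sec:tail}. Theorems~\ref{thm:count}
and~\ref{thm:rank} are proved in Section~\ref{sec:proofs}.

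\section{Varieties of General Type over Ultrapowers}\label{sec:ultra}

We quote the following result in the form given in
\cite[Theorem 2.16]{BenPorath}.

\begin{thm}[Alp\"oge et al.]\label{thm:UBL}
For every $e\ge 1$ there is a constant $C_e$ with the following property.
Let $Y\subseteq\overline{\Q}^{\,n}$, with $n\le e$, be a variety defined by
polynomials of degree at most $e$. Then $Y\cap\Q^n$ is covered by at most
$C_e$ irreducible closed subsets of $Y$, each defined by polynomials of
degree at most $C_e$, and each either a point or not of general type.
\end{thm}

We also need a standard geometric fact.

\begin{lem}\label{lem:generic}
Let $k\subseteq k'$ be algebraically closed fields of characteristic $0$, and
let $Y/k$ be an irreducible variety of general type. Let
$Y'\subseteq Y_{k'}$ be an irreducible subvariety of positive dimension,
containing a point which is generic in $Y$ over $k$. Then $Y'$ is of general
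type.
\end{lem}
\begin{proof}
Spread out $Y'$ to a family over $k$ of subvarieties of $Y$. This family
dominates $Y$. Over a general subvariety of the base of suitable dimension,
its total space is dominant and generically finite over $Y$, and so is of
general type. By easy addition the general member of the family is of general
type.
\end{proof}

Fix a non-principal ultrafilter on the positive integers, and write $\sQ$,
$\sK$ and ${}^*\OO$ for the corresponding ultrapowers. Note that
$\sK=K\otimes_\Q\sQ$.

\begin{lem}\label{lem:BL}
Let $Y/\sK$ be a geometrically irreducible variety of general type and of
positive dimension. Then $Y(\sK)$ is not Zariski dense in $Y$.
\end{lem}
\begin{proof}
We may suppose that $Y$ is affine. First let $K=\Q$. Then $Y$ is an
ultraproduct of varieties $Y_m/\Q$ defined by polynomials of bounded degree.
Spreading out $Y$ over a finitely generated $\Q$-algebra shows that, for
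almost all $m$, the variety $Y_m$ is geometrically irreducible, of positive
dimension and of general type. By Theorem~\ref{thm:UBL}, some polynomial of
bounded degree vanishes on $Y_m(\Q)$ but not on $Y_m$. By linear algebra it
may be taken to have rational coefficients. The ultraproduct of these
polynomials vanishes on $Y(\sQ)$ but not on $Y$.

Now let $K$ be arbitrary, and suppose that $Y(\sK)$ is dense. Let $R$ be the
Weil restriction of $Y$ to $\sQ$. Geometrically, $R$ is the product
$Y_1\times\cdots\times Y_d$ of the conjugates of $Y$. Some irreducible
component $Z$ of the closure of $R(\sQ)$ dominates $Y$. As $Z(\sQ)$ is dense,
$Z$ is geometrically irreducible, and by Galois conjugation it dominates
every $Y_i$. Let $Z_i$ be the closure of its image in
$Y_1\times\cdots\times Y_i$. By Lemma~\ref{lem:generic}, the components of
the geometric generic fibre of $Z_i\to Z_{i-1}$ are points or are of general
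type. Stein factorization and Viehweg's theorem \cite{Viehweg}, that a
fibration with base and fibre of general type is of general type, show
inductively that each $Z_i$ is of general type. For $Z=Z_d$ this contradicts
the first paragraph.
\end{proof}

\section{A Counting Principle}\label{sec:principle}

Let $L$ be a function field over an algebraically closed field of
characteristic $0$. Let $\nu$ be a divisorial valuation of $L$, with
valuation ring $R_\nu$ and uniformizer $\pi$. Write $\Omega_\nu$ for the
$R_\nu$-module generated by the forms $df/f$, with $f\in L^\times$. The
\textbf{logarithmic order} $\nu(\omega)$ of a rational $p$-form $\omega$ is
the largest $j$ such that $\omega\in\pi^j\bigwedge^p\Omega_\nu$. For a form
of top degree this exceeds the usual order of vanishing by $1$. We have
$\nu(\omega\wedge\omega')\ge\nu(\omega)+\nu(\omega')$. If $\nu$ is extended,
without rescaling, to a larger function field, then logarithmic orders do not
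decrease. They are unchanged if the extension is finite.

By a \textbf{$\Q$-canonical form} we mean a formal $m$-th root of a non-zero
rational $m$-canonical form, for some $m\ge 1$. We extend $\nu$ to these, and
to rational powers of functions, by linearity.

For $x\in K$ put $\|x\|=\max_\sigma|\sigma x|$. For $T\ge 1$ there are $O(T)$
elements $x\in\OO$ with $\|x\|^d\le T$. Fix an infinitely large positive
hyperreal $X$. For a non-empty hyperfinite set $S$ (that is, an ultraproduct
of finite sets), let $\delta(S)$ be the standard part of $\log\#S/\log X$.
We call a hyperfinite set $S\subseteq Z(\sK)$ \textbf{generic in $Z$} if
every proper closed subset of $Z$ contains an infinitesimal proportion of $S$.

\begin{thm}\label{thm:principle}
Let $Z/\sK$ be a geometrically irreducible variety of positive dimension, and
let $L$ be its function field over an algebraic closure $F$ of $\sK$. Let $S$
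be generic in $Z$. Let $f_1,\dotsc,f_n$ be regular functions on $Z$, and let
$e_1,\dotsc,e_n$ be positive rationals, such that
\[
f_i(z)\in{}^*\OO,\qquad \|f_i(z)\|^d\le X^{e_i}\qquad\text{for all $z\in S$}.
\]
For a divisorial valuation $\nu$ of $L$ put
$h(\nu)=\max\{0,-\nu(f_1)/e_1,\dotsc,-\nu(f_n)/e_n\}$. Let $\theta\ge 0$, and
let $\omega_0$, $\omega_1$ be $\Q$-canonical forms such that, for all $\nu$
and for $j=0,1$,
\begin{equation}\label{eqn:admissible}
\nu(\omega_j)\ge
\begin{cases}
1 & \text{if $h(\nu)=0$},\\
-\theta h(\nu) & \text{if $h(\nu)>0$}.
\end{cases}
\end{equation}
Suppose that $L$ is algebraic over the subfield generated over $F$ by the
$f_i$ and a power of $\omega_1/\omega_0$. Then $\delta(S)\le\theta$.
\end{thm}
\begin{proof}
Replacing the $f_i$ and $X$ by powers, and rescaling $\theta$, we may suppose
that all $e_i=1$. Suppose that $\delta(S)>\theta$. Choose integers $k,r\ge 1$
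with
\[
k\theta+2\le r<k\delta(S).
\]
Let $F_0\subset F$ be a countable algebraically closed field over which $Z$,
the $f_i$ and the $\omega_j$ are defined. Write $f_{il}$ for the function
$f_i$ on the $l$-th factor of $Z^k$. Let $W/F_0$ be a smooth projective model
of $Z^k$ on which the map $(1:f_{11}:\cdots:f_{nk})$ to projective space is a
morphism, and let $\Lambda$ be the pull-back of the hyperplane at infinity.

Choose $m$ so that the $\omega_j^m$ are $m$-canonical forms. Let $\Omega$ be
an exterior product on $Z^k$ of $k$ factors, each of which is $\omega_0^m$ or
$\omega_1^m$. We claim that
\begin{equation}\label{eqn:sections}
\Omega,\ f_{il}\Omega\;\in\;H^0(W,m(K_W+r\Lambda)).
\end{equation}
Let $\nu$ correspond to a prime divisor of $W$, and let $\lambda$ be the
multiplicity of that divisor in $\Lambda$. The restriction of $\nu$ to the
function field of each factor is either trivial or a positive integer
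multiple of a divisorial valuation. If it is trivial, then that factor
contributes a regular form to $\Omega$. If $\lambda\ge 1$, then
\eqref{eqn:admissible} gives $\nu(\Omega)\ge -mk\theta\lambda$, so $\Omega$
has a pole of order at most $m(k\theta\lambda+1)\le m(r-1)\lambda$. If
$\lambda=0$, then either all the restrictions are trivial, or
$\nu(\Omega)\ge m$ by \eqref{eqn:admissible}. In both cases $\Omega$ has no
pole. Since $\nu(f_{il})\ge-\lambda$, this proves \eqref{eqn:sections}.

Let $r'$ be the smaller of $r$ and the dimension of the image of $W$ in
projective space. Let $\Phi=(\Phi_1,\dotsc,\Phi_{r'})$ consist of
sufficiently general $\Z$-linear combinations of the $f_{il}$. Then $\Phi$ is
dominant. By Bertini's theorem, for $b\in F^{r'}$ generic over $F_0$, the
members $\Phi_j=b_j$ of $|\Lambda|$ meet transversally in a smooth subvariety
$W_b$. Its canonical class is the restriction of $K_W+r\Lambda$. This is
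adjunction if $r'=r$, and if $r'<r$ we use also that $\Lambda$ is trivial on
$W_b$. The ratios of the sections \eqref{eqn:sections} include the $f_{il}$
and the function $(\omega_1/\omega_0)^m$ on each factor. Hence these sections
define a generically finite map on $W$, and so on each component of $W_b$.
Thus the components of $W_b$ are points or are of general type.

By induction on $k$, the set $S^k$ is generic in $Z^k$. There are only
countably many closed subsets defined over $F_0$. By countable saturation,
there is therefore a hyperfinite $S'\subseteq S^k$ with $\#S'\ge\#S^k/2$, all
of whose points are generic in $Z^k$ over $F_0$. The map $\Phi$ takes
$O(X^r)$ values on $S'$, whereas $\delta(S')>r$. So it takes some value $b$
infinitely often, and this $b$ is generic over $F_0$. The closure of
$S'\cap\Phi^{-1}(b)$ has an irreducible component $Y$ of positive dimension.
The points of $S'$ on $Y$ are dense in $Y$, so $Y$ is geometrically
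irreducible. Each of them is generic in a component of $W_b$ over the
algebraic closure of $F_0(b)$. By Lemma~\ref{lem:generic}, $Y$ is of general
type. This contradicts Lemma~\ref{lem:BL}.
\end{proof}

\section{Elliptic Curves and Klein Quartics}\label{sec:klein}

We first normalize Weierstrass equations. Let $K_\infty=K\otimes\R$, and for
$(A,B)\in K_\infty^2$ put
\[
D=4A^3+27B^2,\qquad h_\sigma=\max\{4|\sigma A|^3,\;27|\sigma B|^2\}.
\]
Fix a half-open fundamental parallelepiped $\Pi$ for the lattice of vectors
$(12\log|\sigma u|)_\sigma$ with $u\in\OO^\times$. Let
$\cF\subset K_\infty^2$ be the set where all $h_\sigma>0$ and
$(\log h_\sigma)_\sigma\in\Pi+\R\cdot(1,\dotsc,1)$. Fix integral ideals
$\fa_1,\dotsc,\fa_{h_K}$ representing the class group. We call
$(A,B)\in\OO^2\cap\cF$ \textbf{reduced} if $D\ne 0$ and $\fa(A,B)$ is one of
the $\fa_i$. Every $E/K$ is given by a reduced pair, which is unique up to
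the action of the roots of unity, and then $h_\sigma\asymp H(E)^{1/d}$ for
all $\sigma$.

Let $\Sigma$ be the set of primes dividing $6\fa_1\cdots\fa_{h_K}$. For a
reduced pair and a prime $\fp$, write $f_\fp$ for the conductor exponent and
put
\[
u_\fp=\min\{v_\fp(4A^3),\;v_\fp(27B^2)\}.
\]
For $\fp\in\Sigma$ we have $u_\fp=O(1)$. For $\fp\notin\Sigma$ the equation
is minimal. In that case either $u_\fp=0$ and $f_\fp=\min\{1,v_\fp(D)\}$, or
$u_\fp\in\{2,3,4,6,8,9,10\}$ and $f_\fp=2$.

\begin{lem}\label{lem:twists}
The number of $E/K$ with $N(E)\le X$ and with a given $j$-invariant is
$O_\varepsilon(X^{1/2+\varepsilon})$, uniformly in the $j$-invariant.
\end{lem}
\begin{proof}
There are $O(X^{1/2})$ possibilities for the set $\Sigma'$ of primes of
additive reduction. Two curves with the same $j$-invariant and the same
$\Sigma'$ are quadratic, quartic or sextic twists of each other. Comparing
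reduced pairs shows that the twisting parameter may be taken to be a unit
outside $\Sigma\cup\Sigma'$. This leaves $O(6^{\#\Sigma'})$ possibilities,
which is $O_\varepsilon(X^\varepsilon)$.
\end{proof}

Write $f(x)=x^3+Ax+B$, and let $\psi(x)=12xf(x)-f'(x)^2$ be the $3$-division
polynomial.

\begin{lem}\label{lem:local}
Let $(A,B)$ be reduced. For each prime $\fp$ there are $r\in\OO_\fp$ and an
integer $k_\fp\ge 0$ such that
\[
v_\fp(f'(r))\ge k_\fp,\qquad v_\fp(f(r))\ge 2k_\fp,\qquad
v_\fp(\psi(r))\ge 3k_\fp,
\]
and such that $v_\fp(D)-3k_\fp$ is non-negative, at most $2f_\fp$ if
$\fp\notin\Sigma$, and $O(1)$ if $\fp\in\Sigma$.
\end{lem}
\begin{proof}
Write $v=v_\fp(D)$ and $u=u_\fp$. If $v=u$ we take $r=0$. If $v>u$ then
$v_\fp(4A^3)=v_\fp(27B^2)$, and we take $r=-3B/2A$. In this case $r$ and
$B/2$ belong to $\OO_\fp$, and
\begin{equation}\label{eqn:node}
f'(r)=A\cdot\frac{D}{4A^3},\qquad f(r)=-\frac{B}{2}\cdot\frac{D}{4A^3}.
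\end{equation}
So if $\fp\in\Sigma$ or $u=0$, we may take $k_\fp=\lfloor(v-u)/3\rfloor$.

Otherwise $f_\fp=2$, and we take $k_\fp=\lfloor(v-2)/3\rfloor$, so that
$2\le v-3k_\fp\le 4$. Suppose $v=u$. We need $2v_\fp(A)\ge 3k_\fp$ and
$v_\fp(B)\ge 2k_\fp$. These hold because $k_\fp=0,1,2$ for $u\le 4$, $u=6$,
$u\ge 8$ respectively. Suppose $v>u$. Then $v_\fp(A)=2$, $v_\fp(B)=3$ and
$v_\fp(r)=1$. By \eqref{eqn:node}, the valuations of $f'(r)$, $f(r)$,
$\psi(r)$ are at least $v-4$, $v-3$, $v-2$ respectively, which suffices as
$v\ge 7$.
\end{proof}

A binary quartic $G=\sum_{l=0}^4a_lx^{4-l}y^l$ has invariants
\begin{align*}
I(G)&=12a_0a_4-3a_1a_3+a_2^2,\\
J(G)&=72a_0a_2a_4+9a_1a_2a_3-27a_0a_3^2-27a_1^2a_4-2a_2^3.
\end{align*}
It has covariants $P_G$ and $Q_G$, of degrees $4$ and $6$ in $(x,y)$, with
\[
P_G(1,0)=3a_1^2-8a_0a_2,\qquad Q_G(1,0)=a_1^3+8a_0^2a_3-4a_0a_1a_2.
\]
We call $G$ a \textbf{Klein quartic} if $I(G)=0$ and $J(G)\ne 0$. Such a form
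has distinct roots, and hence finite stabilizer in $\GL_2$. For a Klein
quartic the classical syzygy (see for example \cite{Cremona}) reads
\begin{equation}\label{eqn:syzygy}
P_G^3-27Q_G^2=64J(G)G^3.
\end{equation}

For $1\le i\le 11$ write $i=\alpha_i+3\beta_i$ with $0\le\alpha_i\le 2$ and
$0\le\beta_i\le 3$. Let $V\subset\Aff^5\times\Aff^2\times\Gm^{11}$ be the
variety of triples $(G,w,t)$ satisfying
\begin{equation}\label{eqn:V}
I(G)=0,\qquad J(G)=\prod_i t_i^{\alpha_i},\qquad G(w)=\prod_i t_i^{\beta_i}.
\end{equation}
We write $w=(w_1,w_2)$, and consider on $V$ the functions
\begin{equation}\label{eqn:functions}
P=P_G(w),\qquad Q=Q_G(w),\qquad \Delta=J(G)G(w)^3,\qquad
\jmath=\frac{P^3}{64\Delta}.
\end{equation}
Note that $\Delta=\prod t_i^{\,i}$ on $V$. We say that a point of $V(K)$
\textbf{represents} the elliptic curve $y^2=x^3-(P/144)x+Q/864$, whose
$j$-invariant is $1728\jmath$.

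\begin{lem}\label{lem:points}
Let $E/K$ be an elliptic curve. There are non-zero $t_1,\dotsc,t_{11}\in\OO$,
a real number $\rho\ge 1$, and a set of $\gg\rho^d$ points $(G,w,t)\in V(K)$
with this value of $t$, all representing $E$, with the following properties.
Here $T=\prod\|t_i\|^{\alpha_i}$.
\begin{enumerate}[(i)]
\item $\prod\|t_i\|^d\ll N(E)$.
\item $a_l\in\OO$ and $\|a_l\|\ll T^{1/3}\rho^{l-2}$ for $0\le l\le 4$.
\item $\rho\ll T^{1/3}$.
\item If $w_2=0$ at one of these points, then $H(E)\ll(T^2\rho^{-6})^d$.
\end{enumerate}
\end{lem}
\begin{proof}
Take a reduced pair for $E$, and let $\fk=\prod\fp^{k_\fp}$. By
Lemma~\ref{lem:local}, the vector $(v_\fp(D)-3k_\fp,\ k_\fp\bmod 4)$ is a sum
of at most $f_\fp$ of the vectors $(\alpha_i,\beta_i)$ if $\fp\notin\Sigma$,
and of $O(1)$ of them if $\fp\in\Sigma$. So there are integral ideals $\ft_i$
and $\fz$ with
\[
D\fk^{-3}=\prod\ft_i^{\alpha_i},\qquad \fk=\fz^4\prod\ft_i^{\beta_i},\qquad
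\prod\Nm(\ft_i)\ll N(E).
\]
By Minkowski's theorem, each non-zero ideal $\fm$ contains some $x\ne 0$ with
$\|x\|^d\ll\Nm(\fm)$, and then $x\fm^{-1}$ belongs to a fixed finite set of
ideals. Choose such elements $k\in\fk$, $z\in\fz$ and $t_i\in\ft_i$. Choose
$r\in\OO$ satisfying the inequalities of Lemma~\ref{lem:local} at every
prime, and let
\[
G_0=3kx^4+12rx^3y+\frac{6f'(r)}{k}x^2y^2+\frac{12f(r)}{k^2}xy^3
+\frac{\psi(r)}{k^3}y^4.
\]
Thus $G_0(x,1)=\psi(kx+r)/k^3$. The coefficients of $G_0$ have bounded
denominators, and a direct calculation gives
\[
I(G_0)=0,\quad J(G_0)=-432D/k^3,\quad P_{G_0}(1,0)=-144A,\quad
Q_{G_0}(1,0)=864B.
\]
The unit group is finitely generated. So, after multiplying first $k$ and
then $z$ by suitable units, we have
\[
J(G_0)=c_1\prod t_i^{\alpha_i},\qquad G_0(w_0)=c_2\prod t_i^{\beta_i},\qquad
w_0=(1/z,0),
\]
where $c_1$, $c_2$ belong to a fixed finite subset of $K^\times$.

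Over $\R$ and over $\C$, the Klein quartics with $J=1$ form finitely many
$\SL_2$-orbits, since the orbits are open. Hence $G_0=T^{1/3}G_1\circ g$,
where $g\in\SL_2(K_\infty)$ and $G_1$ has bounded coefficients in $K_\infty$.
By reduction theory \cite[\S 13]{Borel} we may write
\[
g=g_1\begin{pmatrix}\rho^{-1/2}&0\\0&\rho^{1/2}\end{pmatrix}g_2^{-1},
\]
where $g_1$ lies in a fixed compact set, $\rho\ge 1$ is real, and
$g_2\in\SL_2(K)$ has bounded denominators. For $b\in\OO$ with $\|b\|\le\rho$
put $g(b)=g_2\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and
\[
G=C^4G_0\circ g(b),\qquad w=g(b)^{-1}w_0.
\]
Here $C$ is a fixed positive integer, chosen so that $G$, $C^{12}c_1$ and
$C^4c_2$ are integral. These $\gg\rho^d$ forms $G$ are distinct and satisfy
the bounds in (ii). Replace $t_1$ by $C^{12}c_1t_1$ and $t_3$ by $C^4c_2t_3$.
This changes $T$ by a bounded factor, and (i) holds. Now $(G,w,t)\in V(K)$,
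and $(P,Q)=(-144\lambda^4A,\,864\lambda^6B)$ with $\lambda=C^2/z$. So this
point represents $E$.

As $G$ has distinct roots, $a_0$ and $a_1$ are not both zero. Thus (ii)
implies (iii). Finally, if $w_2=0$ then $E$ has the model with coefficients
$-P_G(1,0)/144$ and $Q_G(1,0)/864$. These have bounded denominators, and by
(ii) their conjugates are $O(T^{2/3}\rho^{-2})$ and $O(T\rho^{-3})$
respectively. This gives (iv).
\end{proof}

\section{Bounds for the Orders of Differential Forms}\label{sec:forms}

In this section $L$ is a function field over an algebraically closed field
$F$ of characteristic $0$, and $\nu$ is a divisorial valuation of $L$.

\begin{lem}\label{lem:cusp}
Let $x,y\in L$ and $c\in F^\times$, and suppose $z=x^3+cy^2\ne 0$. Then
\[
\nu(2x\,dy-3y\,dx)\ge\nu(z)-\tfrac16\min\{3\nu(x),\nu(z)\}.
\]
\end{lem}
\begin{proof}
Put $u=\min\{3\nu(x),2\nu(y)\}=\min\{3\nu(x),\nu(z)\}$. If $\nu(z)=u$, then
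the left-hand side is at least $\nu(x)+\nu(y)\ge 5u/6$. Otherwise
$3\nu(x)=2\nu(y)=u$, and we use the identity
$2x\,dy-3y\,dx=(x^4/cy)\,d(z/x^3)$.
\end{proof}

Let $G$ be a Klein quartic. As its stabilizer is finite, the four quartics
$xG_x$, $yG_x$, $xG_y$, $yG_y$ form a basis for the tangent space to $I=0$ at
$G$. Hence there is a unique $2\times 2$ matrix $\mathbf{M}$ of regular
$1$-forms on the variety of Klein quartics such that
\[
\sum_l x^{4-l}y^l\,da_l=(G_x,\;G_y)\,\mathbf{M}\begin{pmatrix}x\\y\end{pmatrix}.
\]
For a Klein quartic $G$ over $L$ we write $\mathbf{M}(G)$ for its pull-back.
For $c\in L^\times$ and $g\in\GL_2(L)$, the chain rule gives
\begin{equation}\label{eqn:gauge}
\mathbf{M}(c\,G\circ g)=g^{-1}\mathbf{M}(G)g+g^{-1}dg+\frac{dc}{4c}\cdot\mathbf{1}.
\end{equation}

\begin{lem}\label{lem:wedge}
Let $G$ be a Klein quartic over $L$ with coefficients in $R_\nu$. Any wedge
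product of entries of $\mathbf{M}(G)$ and of elements of $\Omega_\nu$ has
logarithmic order at least $-\nu(J(G))/6$.
\end{lem}
\begin{proof}
It is enough to find a single $1$-form $\mu$, with
$\nu(\mu)\ge-\nu(J(G))/6$, such that the entries of $\mathbf{M}(G)$ lie in
$\Omega_\nu+R_\nu\mu$. After a substitution in $\SL_2(F)$, we may suppose
that $a_0$ has the least valuation among the coefficients. Then
$G=a_0G_1(x+ry,y)$, where
\[
G_1=x^4+2Ax^2y^2+4Bxy^3-\tfrac13A^2y^4,\qquad r,A,B\in R_\nu.
\]
We have $J(G)=-16a_0^3D$ with $D=4A^3+27B^2$. By \eqref{eqn:gauge} we may
replace $G$ by $G_1$. One checks that
\[
dG_1=\frac{dD}{6D}\,y\partial_yG_1+\mu\,(x\partial_y-Ay\partial_x)G_1,\qquad
\mu=-\frac{3(2A\,dB-3B\,dA)}{2D}.
\]
Lemma~\ref{lem:cusp} gives $\nu(\mu)\ge-\nu(D)/6$, as required.
\end{proof}

Let $G$ be a Klein quartic over $L$, and let $w\in L^2$ with $G(w)\ne 0$.
Define $P$, $Q$, $\Delta$, $\jmath$ by \eqref{eqn:functions}, suppose that
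$\jmath\notin F$, and put
\[
\xi=\Delta^{-5/6}(2P\,dQ-3Q\,dP).
\]
By \eqref{eqn:syzygy}, $\xi$ is a constant multiple of
$\jmath^{-2/3}(\jmath-1)^{-1/2}d\jmath$. In particular $\nu(\xi)$ is
unchanged if we rescale $G$ or $w$, or replace $(G,w)$ by
$(G\circ g,g^{-1}w)$. We call $w$ \textbf{primitive} if
$\min\{\nu(w_1),\nu(w_2)\}=0$.

\begin{lem}\label{lem:xi}
Suppose that $G$ has coefficients in $R_\nu$ and that $w$ is primitive. Then
\[
\nu(\xi)\ge 0,\qquad \nu(G(w))\le\nu(J(G))+2\nu(\xi).
\]
\end{lem}
\begin{proof}
We may suppose that $w=(1,0)$. Write $j=\nu(J(G))$. By Lemma~\ref{lem:cusp},
\[
6\nu(\xi)\ge\max\{0,\;j+3\nu(a_0)-3\nu(P)\}.
\]
This proves the lemma if $\nu(a_0)\le j$ or $\nu(P)\le 4j/3$. Suppose then
that $\nu(a_0)>j$ and $\nu(P)>4j/3$. As $I(G)=0$, we have
$2\nu(a_2)\ge\min\{\nu(a_0),\nu(a_1)\}$. If $\nu(a_1)\le 2j/3$, then both
terms on the right of $3a_1^2=P+8a_0a_2$ have valuation greater than
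$2\nu(a_1)$, which is absurd. Hence $\nu(a_1)>2j/3$ and $\nu(a_2)>j/3$. But
then every monomial of $J(G)$ has valuation greater than $j$, a contradiction.
\end{proof}

Now let $Z\subseteq V_F$ be an irreducible subvariety on which $\jmath$ is
non-constant, and let $L=F(Z)$. For a fixed Klein quartic $G$, the function
$\jmath$ of $(w_1:w_2)$ is non-constant, since $P_G$ does not vanish at the
roots of $G$. So $L$ is algebraic over the field generated by $\jmath$, the
$a_l$ and the $t_i$. We may therefore choose a wedge product $\Theta$ of
$\dim Z-1$ forms, taken from the entries of $\mathbf{M}(G)$ and the
$dt_i/t_i$, such that $d\jmath\wedge\Theta\ne 0$ on $Z$. Put
\[
(\varphi,\epsilon)=
\begin{cases}
(w_2^4/G(w),\;+1) & \text{if $w_2$ is not identically zero on $Z$},\\
(w_1^4/G(w),\;-1) & \text{otherwise}.
\end{cases}
\]
By \eqref{eqn:V}, the field $L$ is also algebraic over the field generated by
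$\varphi$, the $a_l$ and the $t_i$. Let $\gamma_1=5/6$, and let
$\gamma_i=49/60$ for $2\le i\le 11$. For rational $0\le\kappa\le 1/20$ define
the $\Q$-canonical form
\[
\omega_\kappa=\varphi^\kappa\prod_i t_i^{\gamma_i}\cdot\xi\wedge\Theta.
\]
The next two lemmas provide the two halves of \eqref{eqn:admissible}.

\begin{lem}\label{lem:finite}
Suppose that all $\nu(a_l)\ge 0$ and all $\nu(t_i)\ge 0$. Then
$\nu(\omega_\kappa)\ge 1$.
\end{lem}
\begin{proof}
Let $w'$ be a primitive multiple of $w$, and put
\[
m=\sum\nu(t_i),\qquad j=\nu(J(G)),\qquad b=\nu(G(w')),\qquad e=\nu(\xi).
\]
By \eqref{eqn:V} and the definition of $\xi$,
\[
j=\sum\alpha_i\nu(t_i)\le 2m,\qquad b\equiv\sum\beta_i\nu(t_i)\pmod 4,\qquad
e\equiv\frac16\sum i\,\nu(t_i)\pmod 1.
\]
By Lemma~\ref{lem:xi} we have $e\ge 0$ and $0\le b\le j+2e$. Moreover
$\nu(\varphi)\ge-b$. Since $\nu(\Theta)$ is an integer, Lemma~\ref{lem:wedge}
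gives $\nu(\Theta)\ge-\lfloor j/6\rfloor$. Thus
\begin{align}
\nu(\omega_\kappa)&\ge\sum\gamma_i\nu(t_i)-\lfloor j/6\rfloor+e-\frac{b}{20}
\label{eqn:first}\\
&\ge\sum\gamma_i\nu(t_i)-\lfloor j/6\rfloor-\frac{j}{20}+\frac{9e}{10}.
\label{eqn:second}
\end{align}
If $m\ge 3$, then \eqref{eqn:second} is at least
$(49/60-1/3-1/10)m=23m/60>1$. If $m=2$, then $j\le 4$ and \eqref{eqn:second}
is at least $49/30-1/5>1$.

Suppose that $m=1$, say $\nu(t_i)=1$, and that $i\ne 1$. We claim that
$e\ge 1/3$. For $i\ne 6,7$ this follows from the congruence for $e$. For
$i=6,7$ we have $b\ge 2$ and $j\le 1$, so $e\ge 1/2$. Hence
\eqref{eqn:second} is at least $49/60-1/10+3/10>1$.

There remain the case $m=0$, and the case $m=\nu(t_1)=1$. In both, $j\le 1$
and $4\mid b$. If $b\ge 4$, then $e\ge 3/2$ and \eqref{eqn:second} exceeds
$1$. So let $b=0$. If $m=1$, then $e\ge 1/6$ and \eqref{eqn:first} is at
least $5/6+1/6=1$. If $m=0$, then the $t_i$ are units and $w$ is primitive,
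so $(G,w,t)\in V(R_\nu)$. The form $(2P\,dQ-3Q\,dP)\wedge\Theta$ is then
regular at $\nu$. Being of top degree, it has logarithmic order at least $1$.
As $\nu(\Delta)=0$ and $\nu(\varphi)\ge 0$, the same holds for
$\omega_\kappa$.
\end{proof}

\begin{lem}\label{lem:infinite}
Let $n_1,\dotsc,n_{11},s\ge 0$ and $h>0$ be rational, and put
$n=\sum\alpha_in_i$. Suppose that
\[
\nu(t_i)\ge-n_ih,\qquad \nu(a_l)\ge-\bigl(n/3+(l-2)s\bigr)h
\]
for all $i$ and $l$. Then, with $\lambda=n/3+2\epsilon s$,
\[
\nu(\omega_\kappa)\ge-\Bigl(\sum\gamma_in_i+s-\kappa\lambda\Bigr)h.
\]
\end{lem}
\begin{proof}
Pass to a finite extension of $L$ containing an element $\tau$ with
$\nu(\tau)=h$, together with the rational powers of $\tau$ used below. Put
\[
t_i'=\tau^{n_i}t_i,\qquad G'(x,y)=\tau^{n/3}G(\tau^{-s/2}x,\tau^{s/2}y).
\]
Then $G'$ and the $t_i'$ are integral, and $J(G')=\prod(t_i')^{\alpha_i}$.
Let $w'$ be a primitive multiple of $(\tau^{s/2}w_1,\tau^{-s/2}w_2)$, and put
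\[
m=\sum\nu(t_i'),\qquad j=\nu(J(G')),\qquad b=\nu(G'(w')),\qquad e=\nu(\xi).
\]
As before $j\le 2m$, and Lemma~\ref{lem:xi} applied to $(G',w')$ gives
$e\ge 0$ and $0\le b\le j+2e$.

We have $\varphi=\tau^\lambda\ell^4/G'(w')$, where $\ell$ is a coordinate of
$w'$. Hence $\nu(\varphi)\ge\lambda h-b$. By \eqref{eqn:gauge}, the diagonal
entries of $\mathbf{M}(G)$ and $\mathbf{M}(G')$ differ by constant multiples
of $d\tau/\tau$, while the two off-diagonal entries differ by the factors
$\tau^s$ and $\tau^{-s}$. No entry occurs twice in $\Theta$. So
Lemma~\ref{lem:wedge} applied to $G'$ gives $\nu(\Theta)\ge-sh-j/6$.
Therefore
\[
\nu(\omega_\kappa)+\Bigl(\sum\gamma_in_i+s-\kappa\lambda\Bigr)h
\;\ge\;\frac{49m}{60}-\frac j6+e-\frac b{20}\;\ge\;\frac{23m}{60}\;\ge\;0.
\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:large}}\label{sec:large}

By Shafarevich's theorem the set to be counted is finite for each $X$. So if
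Theorem~\ref{thm:large} is false, it fails along a sequence of values of $X$
tending to infinity. Passing to subsets and taking an ultraproduct, we obtain
an infinitely large $X$ and a hyperfinite set $\cE$ of elliptic curves with
$N(E)\le X$ and $H(E)>X^{1+\eta}$, such that
\begin{equation}\label{eqn:toomany}
\frac56-\frac{\eta}{60}<\delta(\cE)<\infty.
\end{equation}
Apply Lemma~\ref{lem:points} to each member of $\cE$. By parts (i) and (iii),
the numbers $\|t_i\|$ and $\rho$ lie between $1$ and $X^{O(1)}$. Shrinking
$\cE$ without changing $\delta(\cE)$, we may suppose that each of them lies
in a single dyadic interval. Let $n_i$ and $s$ be the standard parts of
$d\log\|t_i\|/\log X$ and $d\log\rho/\log X$. Put
\[
n=\sum\alpha_in_i,\qquad n_*=n_2+\cdots+n_{11}.
\]
By Lemma~\ref{lem:points}(i),
\begin{equation}\label{eqn:budget}
n_1+n_*\le 1,\qquad n_1\le n\le 1+n_*.
\end{equation}

Take the same number $X^{s+o(1)}$ of the points given by
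Lemma~\ref{lem:points} for each member of $\cE$, and let $S_0\subset V(\sK)$
be the resulting set. A point represents only one curve, so
$\delta(S_0)=\delta(\cE)+s$. Let $Z$ be a minimal closed subset of $V$ over
$\sK$ such that $S=S_0\cap Z$ satisfies $\delta(S)=\delta(S_0)$. Then $Z$ is
irreducible and $S$ is generic in $Z$. In particular $S$ is dense, so $Z$ is
geometrically irreducible. If $\jmath$ were constant on $Z$, then
Lemma~\ref{lem:twists} would give $\delta(S)\le 1/2+s$, contrary to
\eqref{eqn:toomany}. So the constructions of Section~\ref{sec:forms} apply to
$Z$.

Choose rationals $n_i'>n_i$ and $s'\ge 0$, as close as we please to $n_i$ and
$s$, such that
\[
e_l:=\frac13\sum\alpha_in_i'+(l-2)s'\;>\;\frac n3+(l-2)s\qquad(0\le l\le 4).
\]
On $S$ we have $\|t_i\|^d<X^{n_i'}$, and $\|a_l\|^d<X^{e_l}$ by
Lemma~\ref{lem:points}(ii). If $e_l\le 0$, then $a_l$ vanishes on $S$, and
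hence on $Z$. We apply Theorem~\ref{thm:principle} to the functions $t_i$,
with exponents $n_i'$, and to those $a_l$ for which $e_l>0$. For the two
forms we take $\omega_\kappa$ with two distinct values of $\kappa$ close to
$1/20$. Their ratio is a non-zero power of $\varphi$, so the hypothesis on
the function field holds. Lemmas~\ref{lem:finite} and~\ref{lem:infinite}
supply \eqref{eqn:admissible}. Now let $n_i'\to n_i$, $s'\to s$ and
$\kappa\to 1/20$. We obtain
\[
\delta(\cE)+s\le\max\Bigl\{0,\;\sum\gamma_in_i+s-\frac{\lambda}{20}\Bigr\},
\qquad \lambda=\frac n3+2\epsilon s.
\]
The left-hand side is positive, so
\begin{equation}\label{eqn:key}
\delta(\cE)\le\frac56n_1+\frac{49}{60}n_*-\frac{\lambda}{20}.
\end{equation}

Suppose first that $\epsilon=1$. Then $\lambda\ge n_1/3$, and
\eqref{eqn:budget} and \eqref{eqn:key} give $\delta(\cE)\le 49/60$. As
$\eta\le 1$, this contradicts \eqref{eqn:toomany}.

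Suppose next that $\epsilon=-1$, so that $w_2=0$ on $S$. By
Lemma~\ref{lem:points}(iv),
\[
1+\eta\le 2n-6s=n+3\lambda.
\]
Hence $3\lambda\ge\eta-n_*$ by \eqref{eqn:budget}, and \eqref{eqn:key} gives
\[
\delta(\cE)\le\frac56-\frac{n_*}{60}-\frac{\eta-n_*}{60}
=\frac56-\frac{\eta}{60}.
\]
This again contradicts \eqref{eqn:toomany}, and Theorem~\ref{thm:large} is
proved.

\section{Proof of Theorem~\ref{thm:tail}}\label{sec:tail}

This section uses only standard sieve arguments.

\begin{lem}\label{lem:square}
Let $Y,R\ge 1$. The number of $(A,B)\in\OO^2$ with $\|A\|^d\ll Y^{1/3}$,
$\|B\|^d\ll Y^{1/2}$ and $D\ne 0$, such that $\fp^2\mid D$ for some
$\fp\notin\Sigma$ of norm greater than $R$, is $O(Y^{5/6}/R+Y^{11/15})$.
\end{lem}
\begin{proof}
A residue class modulo $\fm$ contains $O(T/\Nm(\fm)+1)$ elements $x$ with
$\|x\|^d\le T$, and $\fm$ itself contains $O(T/\Nm(\fm))$ non-zero ones. We
may discard the $O(Y^{1/2})$ pairs with $AB=0$. If $\fp\mid A$, then
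$\fp\mid B$, and such pairs number $\ll\sum_\fp Y^{5/6}/\Nm(\fp)^2\ll Y^{5/6}/R$.
If $\fp\nmid A$, then $B$ lies in one of at most two classes modulo $\fp^2$.
So the primes of norm at most $Y^{2/5}$ contribute
\[
\ll Y^{1/3}\sum_\fp\bigl(Y^{1/2}/\Nm(\fp)^2+1\bigr)\ll Y^{5/6}/R+Y^{11/15}.
\]

Finally let $\Nm(\fp)>Y^{2/5}$. Choose a non-zero $\pi\in\fp$ with
$\|\pi\|^d\ll\Nm(\fp)$; all its conjugates are then $\asymp\Nm(\fp)^{1/d}$ in
absolute value. For a fixed positive integer $c$ we have $cD=k\pi^2$, where
$k\in\OO$ is non-zero and $\|k\|^d\ll Y^{1/5}$. Hence
\[
\bigl(k\pi+B\sqrt{27ck}\bigr)\bigl(k\pi-B\sqrt{27ck}\bigr)=4ckA^3.
\]
Fix $A$ and $k$. The first factor determines $B$. It is an integral divisor
of $4ckA^3$ in a field of degree at most $2d$, and its conjugates are
$Y^{O(1)}$. There are $O(Y^\varepsilon)$ possibilities for the ideal it
generates. Each ideal has $O(Y^\varepsilon)$ such generators, since
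logarithmic unit lattices in bounded degree have minimum bounded away from
zero. These primes therefore contribute $O(Y^{1/3+1/5+2\varepsilon})$.
\end{proof}

For a reduced pair, define the integral ideal
\[
\fq(A,B)=\prod_{\fp\in\Sigma}\fp^{v_\fp(D)}
\prod_{\fp\notin\Sigma}\fp^{v_\fp(D)-f_\fp}.
\]
Then $|\Nm(D)|\le\Nm(\fq(A,B))N(E)$.

\begin{lem}\label{lem:density}
Let $e\ge 1$. The reduced pairs with $\fp^e\mid\fq(A,B)$ lie in a union of
residue classes modulo $\fp^{O(e)}$ of total density $O(\Nm(\fp)^{-e-1})$.
\end{lem}
\begin{proof}
Write $q=\Nm(\fp)$. There are $O(1)$ possible values $u$ of $u_\fp$. Let
$\fp\notin\Sigma$. The pairs with $u_\fp=u$ and $v_\fp(D)\ge u+j$, where
$j\ge 0$, have density $O(q^{-\lceil u/3\rceil-\lceil u/2\rceil-j})$. Indeed,
for $j\ge 1$ and given $A$, the element $B$ lies in at most two classes
modulo $\fp^{u/2+j}$. If $u=0$ we take $j=e+1$. If $u>0$ we take
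$j=\max\{0,e+2-u\}$, and use that $\lceil u/3\rceil+\lceil u/2\rceil\ge u-1$
for $u\le 10$. For the finitely many $\fp\in\Sigma$, one of the partial
derivatives of $D$ has bounded valuation, and Hensel's lemma gives the
density $O(q^{-e})$, which is enough.
\end{proof}

\begin{lem}\label{lem:moderate}
There is some $\gamma_0>0$ such that, for $1\le X\le Y$,
\[
\#\{E/K \; : \; N(E)\le X,\ Y/2<H(E)\le Y\}\ll Y^{5/6}(X/Y)^{9/10}+Y^{5/6-\gamma_0}.
\]
\end{lem}
\begin{proof}
The reduced pairs in question lie in a region of $K_\infty^2$ defined by
inequalities $h_\sigma\asymp Y^{1/d}$. The gradient of $4A^3+27B^2$ vanishes
only at the origin, so $|\Nm(D)|^{-9/10}$ is integrable over the region
$h_\sigma\asymp 1$. By scaling, the part of our region where
$|\Nm(D)|\le\tau Y$ has volume $O(Y^{5/6}\tau^{9/10})$, for any $\tau>0$.

For a suitable constant $C$, put
\[
g(\fq)=\frac{1}{\Nm(\fq)}\prod_{\fp\mid\fq}\frac{C}{\Nm(\fp)}.
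\]
The Euler product shows that $\sum_\fq g(\fq)\Nm(\fq)^{9/10}$ converges. By
Lemma~\ref{lem:density}, the condition $\fq\mid\fq(A,B)$ confines $(A,B)$ to
residue classes of total density at most $g(\fq)$, modulo a rational integer
of size $\Nm(\fq)^{O(1)}$. We count lattice points in each class by
Davenport's lemma \cite{Davenport}. Thus the number of our pairs with
$\fq\mid\fq(A,B)$ and $|\Nm(D)|\le\tau Y$ is
\begin{equation}\label{eqn:davenport}
\ll g(\fq)Y^{5/6}\min\{1,\tau^{9/10}\}+\Nm(\fq)^{O(1)}Y^{5/6-1/(3d)}.
\end{equation}
Let $R$ be a small fixed positive power of $Y$, so that the second term of
\eqref{eqn:davenport}, summed over $\Nm(\fq)\le R^2$, saves a power of $Y$.
We may suppose that $R$ exceeds the norms of the primes in $\Sigma$.

If $\fq=\fq(A,B)$ has norm at most $R^2$, we apply \eqref{eqn:davenport} with
$\tau=\Nm(\fq)X/Y$. The first terms sum to $O(Y^{5/6}(X/Y)^{9/10})$.
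Otherwise $\fq(A,B)$ has either a prime factor of norm greater than $R$, or a
divisor $\fq$ with $R<\Nm(\fq)\le R^2$. The first case is covered by
Lemma~\ref{lem:square}. In the second case the first terms of
\eqref{eqn:davenport} sum to $O(Y^{5/6}R^{-9/10})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
We may suppose that $\gamma_0<5/6$. Choose $0<\eta\le 1$ so small that
$(1+\eta)(5/6-\gamma_0)<5/6$. Sum the bound of Lemma~\ref{lem:moderate} over
$Y=2^jMX\le 2X^{1+\eta}$ with $j\ge 1$, noting that $9/10-5/6=1/15$. The
remaining curves are counted by Theorem~\ref{thm:large}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:count} and~\ref{thm:rank}}
\label{sec:proofs}

Give $K_\infty^2$ the Haar measure for which $\OO^2$ has covolume $1$, and
give $\OO_\fp^2$ the Haar measure of total mass $1$. Let
$\mathcal{M}_\fp\subset\OO_\fp^2$ be the complement of $\fp^4\times\fp^6$.
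Writing $w_K$ for the number of roots of unity in $K$, we put
\begin{equation}\label{eqn:cK}
c_K=\frac{2h_K}{w_K}\,\vol\{(A,B)\in\cF:|\Nm(D)|\le 1\}\,
\prod_\fp\int_{\mathcal{M}_\fp}\Nm(\fp)^{\frac56(v_\fp(D)-f_\fp)}\,dA\,dB.
\end{equation}
The volume is finite, by the first paragraph of the proof of
Lemma~\ref{lem:moderate} summed over dyadic $Y$. By the proof of
Lemma~\ref{lem:density} each integral is finite, and equals
$1+O(\Nm(\fp)^{-7/6})$. Thus $0<c_K<\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Fix $M\ge 1$. We first count the curves with $N(E)\le X$ and $H(E)\le MX$.
The $O_M(X^{1/2})$ curves with $AB=0$ may be ignored, and each of the others
has exactly $w_K/2$ reduced pairs. Fix $\fa=\fa_i$. We must count the points
of $(\fa^4\times\fa^6)\cap\cF$ which satisfy $\fa(A,B)=\fa$ and
\[
\prod_\sigma h_\sigma\le MX\Nm(\fa)^{12},\qquad
0<|\Nm(D)|\le X\Nm(\fa)^{12}\prod_\fp\lambda_\fp,
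\]
where $\lambda_\fp=\Nm(\fp)^{v_\fp(D)-12v_\fp(\fa)-f_\fp}$.

Let $R$ exceed the norms of the primes in $\Sigma$. Impose the condition
$\fa(A,B)=\fa$ only at the primes of norm at most $R$, and restrict the
product to those primes. This affects only pairs with $\fp^2\mid D$ for some
$\fp$ of norm greater than $R$. By Lemma~\ref{lem:square}, it changes the
count by $O_M(X^{5/6}/R+X^{11/15})$.

Each $\lambda_\fp$ is $\fp$-adically locally constant outside the closed null
set $D=0$. For a fixed value $\lambda$ of the restricted product, the
archimedean conditions define a dilate of a bounded Jordan measurable set,
under the action $(A,B)\mapsto(\tau^2A,\tau^3B)$ of $\tau>0$. Its volume is
$X^{5/6}\Nm(\fa)^{10}\,v_M(\lambda)$, where
\[
v_M(\lambda)=\vol\Bigl\{(A,B)\in\cF:\prod_\sigma h_\sigma\le M,\
|\Nm(D)|\le\lambda\Bigr\}.
\]
The lattice $\fa^4\times\fa^6$ has covolume $\Nm(\fa)^{10}$. Count its points
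in residue classes, divide by $X^{5/6}$, and let $X\to\infty$ and then
$R\to\infty$. After rescaling by local generators of $\fa$, the limit is
\[
\int_{\prod_\fp\mathcal{M}_\fp}
v_M\Bigl(\prod_\fp\Nm(\fp)^{v_\fp(D)-f_\fp}\Bigr),
\]
which is independent of $\fa$. As $M\to\infty$, the function $v_M(\lambda)$
increases to $\lambda^{5/6}$ times the volume in \eqref{eqn:cK}. By monotone
convergence,
\[
\lim_{M\to\infty}\;\lim_{X\to\infty}X^{-5/6}\,
\#\{E/K:N(E)\le X,\ H(E)\le MX\}=c_K.
\]
Theorem~\ref{thm:tail} allows us to remove the condition $H(E)\le MX$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Both counting functions have order of magnitude $X^{5/6}$. Since
$N(E)\ll H(E)$, a set of density zero by conductor has density zero by
height. Conversely, by Theorem~\ref{thm:tail}, a set of density zero by
height has upper density $O(M^{-1/15})$ by conductor for every $M\ge 1$. This
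proves (i).

For (ii) we use two known bounds. Shankar \cite{Shankar} showed that the
average size of the $2$-Selmer group of elliptic curves over $K$, ordered by
height, is bounded. Hence
\begin{equation}\label{eqn:selmer}
\sum_{H(E)\le Y}2^{\rank E(K)}\ll Y^{5/6}.
\end{equation}
Moreover $\rank E(K)\ll\log(2N(E))$ for every $E$. This follows from
$2$-descent over $K(E[2])$, a field of degree at most $6d$ whose
discriminant, and hence class number, is $(2N(E))^{O(1)}$.

We now sum the ranks of the curves with $N(E)\le X$. Those with $H(E)\le X$
contribute $O(X^{5/6})$ by \eqref{eqn:selmer}. Take $\eta$ as in the proof of
Theorem~\ref{thm:tail}. By Theorem~\ref{thm:large}, those with
$H(E)>X^{1+\eta}$ contribute $o(X^{5/6})$. The rest satisfy
$2^{j-1}X<H(E)\le 2^jX$ for some $1\le j\ll\log X$. Apply the inequality
$r\le j+2^{r-j}$ to $r=\rank E(K)$. By Theorem~\ref{thm:tail} and
\eqref{eqn:selmer}, the curves with a given $j$ contribute
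\[
\ll j\bigl(2^{-j/15}X^{5/6}+X^{5/6-\gamma}\bigr)+2^{-j/6}X^{5/6}.
\]
The sum over $j$ is $O(X^{5/6})$, and (ii) follows from
Theorem~\ref{thm:count}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{UBL}
L.~Alp\"oge et al.,
\emph{Uniform Bombieri--Lang}, formal proof in Lean, 2026; quoted from
\cite[Theorem 2.16]{BenPorath}.

\bibitem{BD}
M.~A. Bennett and S.~R. Dahmen,
\emph{Klein forms and the generalized superelliptic equation},
Ann. of Math. (2) \textbf{177} (2013), 171--239.

\bibitem{BenPorath}
O.~Ben-Porath,
\emph{Enumerative Galois theory via uniform Bombieri--Lang},
arXiv:2612.46628.

\bibitem{Borel}
A.~Borel,
\emph{Introduction aux groupes arithm\'etiques}, Hermann, Paris, 1969.

\bibitem{BM}
A.~Brumer and O.~McGuinness,
\emph{The behavior of the Mordell--Weil group of elliptic curves},
Bull. Amer. Math. Soc. \textbf{23} (1990), 375--382.

\bibitem{CK}
S.~Chan and P.~Koymans,
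\emph{Counting elliptic curves by discriminant}, arXiv:2611.31390.

\bibitem{Qcase}
\emph{Counting elliptic curves over $\Q$ by conductor}, preprint,
arXiv:2612.24983.

\bibitem{Cowan}
A.~Cowan,
\emph{Conductor distributions of elliptic curves}, arXiv:2408.09745.

\bibitem{Cremona}
J.~E. Cremona,
\emph{Reduction of binary cubic and quartic forms},
LMS J. Comput. Math. \textbf{2} (1999).

\bibitem{DG}
H.~Darmon and A.~Granville,
\emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$},
Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem{Davenport}
H.~Davenport,
\emph{On a principle of Lipschitz},
J. London Math. Soc. \textbf{26} (1951), 179--183; corrigendum,
\textbf{39} (1964), 580.

\bibitem{DK}
W.~Duke and E.~Kowalski,
\emph{A problem of Linnik for elliptic curves and mean-value estimates for
automorphic representations}, Invent. Math. \textbf{139} (2000), 1--39.

\bibitem{Shankar}
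A.~Shankar,
\emph{The average rank of elliptic curves over number fields},
Ph.D. thesis, Princeton University, 2013.

\bibitem{SSW}
A.~N. Shankar, A.~Shankar and X.~Wang,
\emph{Large families of elliptic curves ordered by conductor},
Compos. Math. \textbf{157} (2021), 1538--1583.

\bibitem{Viehweg}
E.~Viehweg,
\emph{Weak positivity and the additivity of the Kodaira dimension for certain
fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

\bibitem{Watkins}
M.~Watkins,
\emph{Some heuristics about elliptic curves},
Experiment. Math. \textbf{17} (2008), 105--125.

\end{thebibliography}
\end{document}
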